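\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\hAut}{\mathrm{hAut}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\GC}{\mathrm{GC}}
\newcommand{\FM}{\mathrm{FM}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\um}{\underline{m}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\hq}{/\!\!/}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{theorem}{Theorem}[section]
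\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{On the rational homotopy of diffeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the higher rational homotopy groups of the tangential structure space of every closed simply-connected smooth manifold of dimension $2n\geq 6$, in all degrees, in terms of graphs labelled by a model of the manifold. We deduce that the higher rational homotopy groups of the group of diffeomorphisms fixing a disc depend only on the real homotopy type and Pontrjagin classes of the manifold.
\end{abstract}
\maketitle

\section{Introduction}

Our starting point is the calculation, by Kupers and Randal-Williams \cite{KRW1} and by Randal-Williams \cite{RW2}, of the rational cohomology of the Torelli groups of $W_g:=\#^g S^n\times S^n$ in a stable range. Their answer is a space of graphs, in which a vertex stands for a twisted Miller--Morita--Mumford class and the relations say how to contract an edge. We shall show that resolving these relations by a differential leads to a description of diffeomorphism groups which needs no stable range, and which applies to all simply-connected manifolds of even dimension at least six.

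Throughout, $M$ is a closed simply-connected oriented smooth manifold of dimension $d=2n\geq 6$. Let $\hAut(TM)$ be the monoid of bundle maps $TM\to TM$ which cover a homotopy equivalence; bundle maps are always fibrewise isomorphisms. Its rational homotopy groups can be read off from a Sullivan model. The difference between it and $\Diff(M)$ is the \emph{tangential structure space}
$$\cS^t(M):=\mathrm{hofib}\bigl(B\Diff(M)\lra B\hAut(TM)\bigr).$$

By a theorem of Lambrechts and Stanley \cite{LS}, the de Rham algebra of $M$ is weakly equivalent to a finite-dimensional commutative differential graded algebra (cdga) $A$, with $A^0=\bR$ and $A^1=0$, on which the fundamental class $\int\colon A^d\to\bR$ defines a perfect pairing. If $M$ is formal then one can take $A=H^*(M;\bR)$. Let $v\in A^d$ have $\int v=1$, and let $\Delta\in A\otimes A$ be the inverse of the pairing on $A^2\oplus\cdots\oplus A^{d-2}$.

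Let $\GC(A)$ be spanned by connected graphs with at least one edge, loops being allowed, whose vertices are labelled multilinearly by elements of $A$. A bivalent vertex must have a label of positive degree, and a univalent vertex with a label of degree $<d$ makes the graph zero. Edges have degree $d-1$, vertices have degree $-d$, labels have their own degree, and isomorphic graphs are identified using the Koszul sign rule. The differential is the sum of the following operations:
\begin{enumerate}[(i)]
\item apply the differential of $A$ to a label;
\item contract an edge which is not a loop and multiply the two labels, with coefficient $-1$;
\item delete a non-separating edge which is not a loop, and multiply the labels at its ends by $\Delta$;
\item delete a loop, and multiply the label of its vertex by $-2v$.
\end{enumerate}
This complex is finite-dimensional in each degree. Its signs are specified in Section \ref{sec:graphs}. Finally, let $\bL_k$ be $\bR$ if $k+d+1\equiv 0 \bmod 4$, and $0$ otherwise.

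\begin{MainThm}\label{thm:A}
For every $k\geq 2$ there is an isomorphism
$$\pi_k(\cS^t(M))\otimes\bR\;\cong\; H^k(\GC(A))^\vee\oplus\bL_k.$$
\end{MainThm}

For example, if $M$ is rationally elliptic then $\pi_k(\hAut(TM))\otimes\bQ=0$ for $k\geq 2d$, and so
$$\pi_k(\Diff(M))\otimes\bR\cong H^{k+1}(\GC(A))^\vee\oplus\bL_{k+1}\quad\text{ for all }k\geq 2d.$$
This covers homogeneous spaces. For $\mathbb{CP}^n$ one takes $A=\bR[x]/(x^{n+1})$ and $\Delta=\sum_{0<i<n}x^i\otimes x^{n-i}$.

In general one also needs the connecting map. The structure space is unchanged if diffeomorphisms and bundle maps are both required to fix a disc $D^d\subset M$, as both fibre over the frame bundle of $M$. The real homotopy groups of $\hAut(TM,D^d)$ are the homology of a complex $\mathfrak a$ of derivations of a Sullivan model of $M\to B\SO(d)$. In Section \ref{sec:B} we construct from this model, and from universal constants depending only on $d$, linear maps
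$$\partial_k\colon H_k(\mathfrak a)\lra H^k(\GC(A))^\vee\oplus\bL_k.$$

\begin{MainThm}\label{thm:B}
For every $k\geq 2$ the isomorphism of Theorem \ref{thm:A} can be chosen so that $\hAut(TM,D^d)\to\cS^t(M)$ induces $\partial_k$. Thus
$$\pi_k(\Diff(M,D^d))\otimes\bR\;\cong\;\ker(\partial_k)\oplus\mathrm{coker}(\partial_{k+1}).$$
In particular the ranks of these groups depend only on the oriented real homotopy type of $M$ and its real Pontrjagin classes.
\end{MainThm}

Sullivan \cite{Su} described $\pi_0(\Diff(M))$ in terms of a minimal model and Pontrjagin classes. For the higher homotopy groups, surgery and pseudoisotopy theory give an answer in the concordance stable range \cite{FH,Bu,WW}, and Berglund and Madsen \cite{BM} give one in all degrees for block diffeomorphisms. The calculations in the literature which go further concern particular manifolds, in ranges or bands of degrees: discs and $W_g$ \cite{KRW3,KrRW}, and solid tori \cite{LM}. Kontsevich's characteristic classes \cite{Ko} give lower bounds for discs \cite{Wa,BW}, and the expected role of graph complexes in that case is discussed in \cite{RW1}.

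Graph complexes attached to a general manifold were introduced by Campos and Willwacher \cite{CW} and by Idrissi \cite{Id}, and $\GC(A)$ is a variant of theirs. Willwacher \cite{Wi} relates such complexes to a real form of embedding calculus, and for $W_g$ their stable cohomology was calculated by Felder, Naef and Willwacher \cite{FNW}. As embedding calculus need not converge in codimension zero, this does not by itself calculate diffeomorphism groups. Our argument says nothing about odd dimensions or nontrivial fundamental groups.

\subsection{Outline}
The idea of studying a fixed manifold by adding many copies of $S^n\times S^n$ to it is due to Weiss \cite{We2}, and was developed in \cite{KRW3}. We add $m$ separate copies of $W_g$ to $M$, and consider the $m$-cube of moduli spaces obtained by letting only some of them take part in the bundle. The initial vertex of this cube is $\cS^t(M)$, and all of its other vertices have large genus. The multiple disjunction theorem of Goodwillie and Klein \cite{GK} says that the cube is highly cartesian, so the initial vertex can be recovered from the others.

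In Section \ref{sec:graphs} we construct a cube of algebras of graphs with the same property. (Algebraically this is an instance of derived specialisation in the sense of Sam and Snowden \cite{SS}, though we will not use that language.) In Section \ref{sec:Torelli} we calculate the stable cohomology of the Torelli spaces of $M\# W_g$ over $M$, by adapting the methods of \cite{KRW1,KRW2,RW2}. In Section \ref{sec:classes} we compare the two cubes using configuration space integrals. The delicate point is to obtain a strictly commuting map of cubes, which we achieve by a special choice of propagator. The theorems are proved in Sections \ref{sec:A} and \ref{sec:B}.

Coefficients are real unless stated otherwise, and $\Sym$ denotes the free graded-commutative algebra. For a simplicial set $X$, we write $\Omega^*(X)$ for the cdga of compatible smooth forms on its simplices $\triangle^p$. A cdga map $\cB\to\Omega^*(X)$ is the same as a map from $X$ to the simplicial set $\langle\cB\rangle:=\mathrm{Hom}(\cB,\Omega^*(\triangle^\bullet))$.

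\section{Algebras of graphs}\label{sec:graphs}

\subsection{Recollection on configuration spaces}
For an oriented $d$-manifold $N$ and a finite set $I$, let $C_I(N)\to N^I$ be the Axelrod--Singer blow-up \cite{AS}. Its codimension one faces are indexed by the subsets $J\subset I$ with $|J|\geq2$. Such a face is a bundle over $C_{I/J}(N)$, whose fibre $\FM(J)$ is the compactified space of configurations of $J$ in $\bR^d$ modulo translation and scaling. We write fibre variables first, and orient $\FM(J)$ so as to give the boundary orientation.

Consider $P:=H^*(B\SO(d))$ as the ring of invariant polynomials, with Euler class $e$. On $\FM(\{1,2\})=S^{d-1}$ fix an $\SO(d)$-equivariant form $\psi$, in the Cartan model, of degree $d-1$ with $\int\psi=1$ and $\dd\psi=e$. It is invariant under the antipodal map, as $-1\in\SO(d)$. For a graph $\gamma$ on the vertex set $J$, without loops or multiple edges, set
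$$c(\gamma):=\int_{\FM(J)}\prod_{ij\in\gamma}\psi_{ij}\;\in P.$$
These integrals are studied in \cite{KW}. We only need the following form of Kontsevich's vanishing lemma \cite{Ko}.

\begin{lemma}\label{lem:local}
If $|J|\geq3$ then $c(\gamma)=0$ unless $\gamma$ is connected and all of its vertices have valence $\geq3$. In that case $c(\gamma)$ has degree $>d$.
\end{lemma}
\begin{proof}
If $\gamma$ is disconnected or has a univalent vertex, the integrand is pulled back from an $\SO(d)$-manifold of smaller dimension. If $i$ is bivalent with neighbours $j$ and $l$, then $x_i\mapsto x_j+x_l-x_i$ preserves the orientation and interchanges two forms of odd degree. In the remaining case the degree is at least $\frac32(d-1)|J|-(d|J|-d-1)>d$.
\end{proof}

\subsection{The construction}
The input consists of:
\begin{enumerate}[(i)]
\item a cdga $R$ under $P$ with $R^0=\bR$ and $R^1=0$, for which we write $\bar R:=R^{>0}$;
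\item a cdga $\Lambda$ and a chain map $\int\colon R\to\Lambda$ of degree $-d$;
\item a finite-dimensional subcomplex $V\subset\bar R$ on which $\int ab$ is a perfect pairing over $\Lambda$;
\item a vector space $H$ of dimension $2g\geq0$, placed in degree $n$, with a nondegenerate $(-1)^n$-symmetric form $\lambda$.
\end{enumerate}
Let $\Delta\in\Lambda\otimes V\otimes V$ be the inverse of the pairing, so that $(\mathrm{id}\otimes\int)(\Delta\cdot(1\otimes a))=a$ for $a\in V$. It is a symmetric cocycle of degree $d$. Let $\omega\in H\otimes H$ be inverse to $\lambda$ in the same sense.

For a finite set $I$ put
$$\mathcal E(I):=\Lambda\otimes(R\otimes\Sym\, H)^{\otimes I}\otimes\Sym(\eta_{ij}=\eta_{ji}\mid i,j\in I),\qquad |\eta_{ij}|=d-1.$$
A monomial is a graph with vertex set $I$, edges $\eta_{ij}$, vertices labelled by $R$, and legs labelled by $H$. Legs count as half-edges, and towards the valence. Subscripts indicate at which vertices an element is placed. Let $\delta'$ be the derivation which extends the differentials of $\Lambda$ and $R$, vanishes on $H$, and has
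$$\delta'\eta_{ij}=\Delta_{ij}+\omega_{ij}\quad(i\neq j),\qquad \delta'\eta_{ii}=\Delta_{ii}+\omega_{ii}-e_i.$$
For $J\subset I$, let $r_J$ be the algebra map which identifies the vertices in $J$ to a single vertex $*$, except that it sends $\eta_{ij}$ to $\psi_{ij}+\eta_{**}$ for distinct $i,j\in J$. Set
$$\delta'':=\sum_{|J|\geq2}\int_{\FM(J)}r_J,\qquad \delta:=\delta'-\delta'',$$
where $P$ acts on the label of $*$. The terms of $\delta''$ with $|J|=2$ contract an edge.

\begin{definition}\label{def:G}
In $\bigoplus_{r\geq0}\mathcal E(\{1,\ldots,r\})_{\Sigma_r}$ give each vertex degree $-d$, and take the span of those graphs in which every vertex of valence $\leq2$ has its label in $\bar R$. Let $\cG(R;H)$ be its quotient by the following relations: a $0$-valent vertex labelled by $a$ is the scalar $\int a\in\Lambda$, and a graph having a univalent vertex labelled by an element of $V$ is zero. We write $\cG(R):=\cG(R;0)$.
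\end{definition}

\begin{lemma}\label{lem:cdga}
With the differential $\delta$ and disjoint union of graphs, $\cG(R;H)$ is a cdga.
\end{lemma}
\begin{proof}
As $\dd\psi=e$, the map $r_J$ intertwines $\delta'$ with $\dd+\delta'$. Since $\FM(J)$ has odd dimension, Stokes' theorem gives $\delta'\delta''+\delta''\delta'=\sum_J\int_{\partial\FM(J)}r_J$. The right-hand side consists of the terms of $\delta''\delta''$ indexed by nested subsets, and the terms indexed by disjoint subsets cancel in pairs. Thus $\delta^2=0$. It is a derivation because $c(\gamma)=0$ for disconnected $\gamma$.

Replacing an edge by $\omega$ preserves valences, and contracting an edge between vertices of valence $\geq3$ gives a vertex of valence $\geq 4$. In every other term of $\delta$, the vertices which are changed have labels in $\bar R$. So the condition on labels is preserved.

The first relation is preserved because $\int$ is a chain map. For the second, suppose that a univalent vertex labelled by $a\in V$ is joined by an edge to a vertex $i$. Replacing this edge by $\Delta$ multiplies the label of $i$ by $a$, which cancels against contracting it. The sets $J$ with $|J|\geq3$ containing the univalent vertex contribute nothing, by Lemma \ref{lem:local}. All other terms still have a univalent vertex labelled in $V$, as do all terms when the half-edge of that vertex is a leg.
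\end{proof}

As a graded algebra, $\cG(R;H)$ is free over $\Lambda$ on the connected graphs with at least one half-edge. A vertex of valence $r$ is labelled by the complex $R_r$, where $R_1=\bar R/V$, $R_2=\bar R$, and $R_r=R$ for $r\geq3$. The differential of an edge is the analogue for $M$ of the contraction formula of \cite[Section 2]{RW2}.

\subsection{Two examples}\label{sec:two}
Choose a Riemannian metric on $M$. Factor the Chern--Weil map as a relative Sullivan algebra $P\to R$ of finite type, with $R^1=0$, followed by a quasi-isomorphism $f_M\colon R\to\Omega^*(M)$. Choose a quasi-isomorphism $\pi\colon R\to A$ respecting the fundamental class. After adjoining contractible pairs of generators to $R$, we may suppose that $\pi$ is surjective.

The first example is $\cG(A;H)$, formed with $\Lambda=\bR$ and $V_A:=A^2\oplus\cdots\oplus A^{d-2}$. Write $\Delta_A$ for the inverse of the pairing. By Lemma \ref{lem:local} only the terms with $|J|=2$ survive in $\delta''$. As $e=\chi(M)v$ and $(\Delta_A)_{ii}=(\chi(M)-2)v$, the complex of indecomposables of $\cG(A)$ is $\GC(A)$.

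The second example is $\cG(R;H)$. Here $V$ is spanned by cocycles representing a basis of $\bigoplus_{0<i<d}H^i(M)$. The cdga $\Lambda$ is freely generated by symbols $\int a$, linear in $a\in R$, modulo $\int a=0$ for $|a|<d$ and $\int a=\langle a,[M]\rangle$ for cocycles $a$ of degree $d$. As $H^{>d}(R)=0$, it is free on an acyclic complex. The matrix of the pairing on $V$ is block triangular with invertible constant diagonal blocks, so it is invertible.

We now compare the two. The orthogonal complement $V'$ of $\pi(V)$ in $V_A$ is acyclic, so there is a symmetric $\xi\in V'\otimes V'$ with $\dd\xi=\pi(\Delta)-\Delta_A$. Define
$$\mathrm{pr}\colon\cG(R;H)\lra\cG(A;H)$$
by applying $\pi$ to labels, sending $\int a$ to $\int\pi(a)$, and sending each $\eta_{ij}$ to $\eta_{ij}+\xi_{ij}$. This commutes with $\delta'$ and with each $r_J$. It respects the relations because $V'$ is orthogonal to $\pi(V)$.

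Suppose that $H=H_1\oplus\cdots\oplus H_m$ is an orthogonal decomposition. For $S\subset\um:=\{1,\ldots,m\}$ put $H_S:=\bigoplus_{j\in S}H_j$. In either algebra let $\mathcal I_S$ be the differential ideal spanned by the graphs having a leg in $H_j$ for every $j\in S$.

\begin{lemma}\label{lem:pr}
The map $\mathrm{pr}$ is a surjective quasi-isomorphism. It has a section $\mathsf s$, as a map of cdgas, which preserves each $\mathcal I_S$.
\end{lemma}
\begin{proof}
Filter by the number of edges. On the associated graded only the differentials of $\Lambda$ and of the labels remain, and $\mathrm{pr}$ is induced by the surjective quasi-isomorphisms $\Lambda\to\bR$ and $R_r\to A_r$. So $\mathrm{pr}$ is a surjective quasi-isomorphism on each $\mathcal I_S$, including $\mathcal I_\emptyset$.

Define $\mathsf s$ on a basis of connected graphs, by induction on the number of edges and then downwards on the degree of the labels. Suppose that the legs of the graph $x$ involve precisely the $H_j$ with $j\in S$. Then $\mathsf s(\delta x)\in\mathcal I_S$ is a cocycle lifting $\delta x$, so $x$ has a lift $\mathsf s(x)\in\mathcal I_S$ with $\delta\mathsf s(x)=\mathsf s(\delta x)$.
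\end{proof}

\subsection{Large genus}

\begin{lemma}\label{lem:degree}
The degree of a graph in $\cG(A;H)$ is at least half its number of half-edges. A connected graph with $l$ legs has degree at least $(n-1)l-d+3$.
\end{lemma}
\begin{proof}
Share the degree of each edge between its two ends. A vertex of valence $r$ with label $a$ then contributes at least $r(n-\frac12)+|a|-d$. This is at least $r/2$, because $|a|=d$ if $r=1$ and $|a|\geq2$ if $r=2$.

A connected graph with first Betti number $b_1$ has degree $1-b_1+\sum(n(r-2)+|a|-1)$, summed over its vertices. Each summand is at least $(n-1)(r-2)$, and $\sum(r-2)=2b_1-2+l$.
\end{proof}

In particular $\cG(A;H)$ is a Sullivan algebra of finite type. For a finite set $F$, let $H^{[F]}\subset H^{\otimes F}$ be the tensors killed by all contractions with $\lambda$. For $g\geq|F|$, Weyl's invariant theory gives
\begin{equation}\label{eq:Weyl}
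H^{\otimes F}=\bigoplus_{\mu}\omega^{\mu}\otimes H^{[F\setminus\mu]},
\end{equation}
where $\mu$ runs over the partial matchings of $F$. Let $\cP(F)$ be the space of partitions of $F$ in which each part of size $r$ has degree $-d$ and is labelled by $H^*(A_r)$. Thus a part of size $1$ is labelled by $H^d(M)$, a part of size $2$ by $H^{>0}(M)$, and a larger part by $H^*(M)$.

\begin{proposition}\label{prop:alg}
If $g\geq 2b+2$, then the graphs without edges give an isomorphism
$$\bigoplus_{r\geq0}\bigl(H^{[r]}\otimes\cP(r)\bigr)_{\Sigma_r}\lra H^*(\cG(A;H))\quad\text{ in degrees }\leq b.$$
\end{proposition}
\begin{proof}
Filter by the number of half-edges. By Lemma \ref{lem:degree} only graphs with at most $2b+2$ of them matter. On the associated graded there remain the differential of $A$ and the replacement of an edge by $\omega$. For a fixed set $F$ of half-edges, the latter is the differential of the complex
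$$\bigoplus_{\mu}\eta^\mu\otimes H^{\otimes F\setminus\mu}\;\cong\;\bigoplus_{\mu'}H^{[F\setminus\mu']}\otimes\bigotimes_{\text{pairs in }\mu'}(\bR\eta\overset{\cong}\lra\bR\omega),$$
where we have used \eqref{eq:Weyl}. Its cohomology is $H^{[F]}$. So the inclusion of the subcomplex of edgeless graphs with legs in some $H^{[F]}$ is a quasi-isomorphism on the relevant filtration quotients.
\end{proof}

\section{Cohomology of Torelli groups}\label{sec:Torelli}

Write $M^\circ$ and $W_{g,1}$ for the complements of open discs in $M$ and $W_g$. Let $N_g:=M^\circ\natural W_{g,1}$, which is the complement of an open disc in $\bar N_g:=M\#W_g$. Fix a bundle map $\ell\colon TN_g\to TM$ covering a collapse map $\bar N_g\to M$ which is constant on $D^d\cup W_{g,1}$. We require that it is homotopic on $M^\circ$ to the derivative of the inclusion, and that it gives each of the $g$ copies of $W_{1,1}$ a framing which is admissible in the sense of \cite{GRW1}. Let $X_g$ be the path component of $\ell$ in
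$$\Bun_\partial(TN_g,TM)\hq\Diff_\partial(N_g),$$
and let $\Gamma:=\pi_1(X_g)$. There is an orthogonal decomposition
$$H^*(\bar N_g)=\ell^*H^*(M)\oplus H,$$
which is preserved by $\Gamma$, with trivial action on the first summand. Let $G$ and $\Gamma_0$ be the image and kernel of the action on $H$. The \emph{Torelli space} $T_g$ is the cover of $X_g$ corresponding to $\Gamma_0$. The group $G$ has finite index in $\mathrm{Sp}_{2g}(\mathbb Z)$ or $\mathrm O_{g,g}(\mathbb Z)$, because this already holds for the image of the framed mapping class group of $W_{g,1}$ \cite{KRW3}. In this section we use rational coefficients, and extend scalars when applying the results.

\subsection{Twisted Miller--Morita--Mumford classes}
Let $p\colon E\to X_g$ be the universal bundle, with its map $\ell\colon E\to M$. For a local system $U$ on $X_g$, the map
$$H^*(X_g;U)\otimes H^{>0}(M)\lra H^*(E,\partial E;U)$$
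is split by the maps $p_!(\ell^*c\cdot-)$ for $c\in H^{<d}(M)$, by Poincar\'e duality. The Serre spectral sequence identifies the complement with $H^{*-n}(X_g;H\otimes U)$. So there is a unique class $\epsilon\in H^n(E,\partial E;H^\vee)$ which restricts to the inclusion of $H$ on each fibre and satisfies
\begin{equation}\label{eq:normal}
p_!(\ell^*c\cdot\epsilon)=0\quad\text{ for all }c\in H^{<d}(M).
\end{equation}
This normalisation is modelled on that of \cite[Section 2.2]{RW2}. To a part of size $r$ labelled by $c\in H^*(M)$ we assign the class $p_!(\ell^*c\cdot\epsilon^r)$, and to a labelled partition the product over its parts.

\begin{proposition}\label{prop:twisted}
For a fixed finite set $F$, this gives an isomorphism $\cP(F)\to H^{*+n|F|}(X_g;(H^{[F]})^\vee)$ in a range of degrees tending to infinity with $g$. In particular $X_g$ is rationally acyclic in such a range.
\end{proposition}
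\begin{proof}
We use the method of \cite[Theorem 3.15]{KRW1}. Let $Y:=K(\bQ,2d)^F$, with fundamental classes $w_i$. Let $X_g^Y$ be the moduli space in which the fibres also carry a map to $Y$, constant on the boundary. As $N_g$ is simply-connected and $N_g\to M\times Y$ is $n$-connected, the theorem of Galatius and Randal-Williams \cite{GRW1,GRW2} applies. It says that in a range of degrees tending to infinity with $g$, fibre integration identifies $H^*(X_g^Y)$ with the free graded-commutative algebra on $H^{>d}(M\times Y)$. The generators are therefore the classes $\kappa_{cw}=p_!(\ell^*c\cdot w)$, with $c$ in a basis of $H^*(M)$ and $w\neq1$ a monomial in the $w_i$.

Let $X'\to X_g$ be the bundle with fibre $K(H,2d-n)^F$, with its tautological classes $\iota_i\in H^{2d-n}(X';H)$. The classes $\langle\epsilon,\iota_i\rangle+\ell^*\mathrm{ev}^*w_i$ define a map
$$X'\times\mathrm{map}_*(M,Y)\lra X_g^Y$$
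over $X_g$, which is an equivalence on fibres. By \eqref{eq:normal}, the $\kappa_{cw_i}$ with $|c|<d$ are pulled back from the second factor, whose cohomology they freely generate. So $H^*(X')$ is freely generated by the remaining $\kappa_{cw}$ in a stable range.

The group $(\bQ^\times)^F$ acts on $X'$ by scaling. The part of $H^*(X')$ of weight $(1,\ldots,1)$ lies in a single row of the Serre spectral sequence, and is $H^*(X_g;(H^\vee)^{\otimes F})$ up to a shift. In a stable range this is therefore the space of partitions of $F$ labelled by $H^*(M)$, with parts of size $1$ labelled by $H^d(M)$. A part of size $2$ labelled by $1$ gives the form $\lambda$. Finally, $(H^{[F]})^\vee$ is the cokernel of the insertions of $\lambda$ into $(H^\vee)^{\otimes F}$, and cohomology preserves this cokernel because the representations are semisimple.
\end{proof}

\subsection{Algebraicity}
All objects here come in sequences indexed by $g$. Call a finite-dimensional representation of $\Gamma$, or of a group mapping onto $\Gamma$, \emph{tame} if its composition factors are summands of powers $H^{\otimes r}$ with $r$ bounded independently of $g$. Call a group with such an action \emph{tame} if it has a finite invariant subnormal series whose quotients are finite, or finitely generated abelian with tame rationalisation.

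Tameness passes to invariant subgroups, quotients and extensions, and to tensor products and duals of representations. By induction up the Postnikov tower, a simply-connected space of finite type with tame homology groups has tame homotopy groups. This applies to $\bar N_g$, and it follows that the homotopy groups of its oriented frame bundle $\Fr(\bar N_g)$ are tame.

The following adapts the argument of \cite{KRW2}. The device of removing a neighbourhood of the $2$-skeleton is also used in \cite{BKK}.

\begin{proposition}\label{prop:tame}
The groups $\Gamma_0$ and $\pi_k(X_g)$, for $k\geq2$, are tame.
\end{proposition}
\begin{proof}
The Moore--Postnikov tower of $M\to B\SO(d)$ filters $\pi_k(\Bun_\partial(TN_g,TM))$, for $k\geq1$, by subquotients of the tame groups $H^i(N_g,\partial;\pi_{i+k}\Fr(M))$. Using also the fibration $\Diff_\partial(N_g)\to\Diff^+(\bar N_g)\to\Fr(\bar N_g)$, it remains to treat the groups $\pi_k(\Diff(\bar N_g))$ for $k\geq1$, and the subgroup of $\pi_0(\Diff(\bar N_g))$ which acts trivially on rational cohomology.

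We start with $\pi_0$. By Cerf's theorem \cite{Ce} and the surgery exact sequence, the kernel of $\pi_0\Diff(\bar N_g)\to\pi_0\hAut(\bar N_g)$ is a quotient of a group which maps equivariantly, with finite kernel, to $[\Sigma(\bar N_g)_+,\mathrm G/\mathrm O]$. So this kernel is tame. By Sullivan \cite[Sections 6 and 10]{Su}, the classes in $\pi_0\hAut(\bar N_g)$ which act trivially on rational cohomology map with finite kernel to an arithmetic subgroup of a unipotent group. The Lie algebra of that group is a subquotient of the degree zero derivations of the minimal model, restricted to its generators of degree $\leq d$. This is tame because the homotopy groups of $\bar N_g$ are.

Now let $k\geq1$. The group $\pi_k(\Diff(\bar N_g))$ is finitely generated: by \cite{BKK} this holds for every closed manifold of even dimension $\geq6$ with finite fundamental group. Let $C\subset\bar N_g$ be the union of $D^d$ and finitely many $2$-handles whose cores generate $\pi_2(\bar N_g)$, and let $C'$ be its closed complement. Both $C'$ and $\partial C'$ are simply-connected and $(C',\partial C')$ is $2$-connected, so $C'$ has a handle decomposition with handles of index $\leq d-3$.

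The group $\Gamma$ acts trivially on $\pi_2(\bar N_g)\cong\pi_2(M)$. By general position and the vanishing of $\pi_2(\SO(d-2))$, each of its elements is therefore represented by a diffeomorphism which fixes $C$ pointwise. The group of elements of $\Gamma$ equipped with such a representative acts by conjugation on the fibration
$$\Diff_\partial(C)\lra\Diff(\bar N_g)\lra\Emb(C',\bar N_g),$$
and acts trivially on the fibre. So it suffices to show that $\pi_k(\Emb(C',\bar N_g))$, based at the inclusion, is tame.

The map to the $r$th stage of the embedding calculus tower is $(r+4-d)$-connected \cite{GW,GK}, so the number of stages involved does not depend on $g$. The first stage is $\Bun(TC',T\bar N_g)$, whose homotopy groups are filtered by subquotients of $H^i(C';\pi_{i+k}\Fr(\bar N_g))$. These are tame, as $H^*(C')$ is tame by the exact sequence of the pair $(\bar N_g,C')$.

By \cite{We1} the $r$th layer is a space of sections over the unordered configuration space of $C'$, prescribed near the fat diagonal. The fibre $F_r$ is the total homotopy fibre of the cube $I\mapsto\Emb(I,\bar N_g)$, for $I\subset\{1,\ldots,r\}$. So the homotopy groups of the layer have finite filtrations with finitely generated abelian quotients, which are rationally subquotients of
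$$H^i((C')^r,\text{fat diagonal})\otimes\pi_{i+k}(F_r).$$
The first factor is tame by induction over the stratification of $(C')^r$ by partitions. The same induction and Poincar\'e duality show that the simply-connected spaces $\Emb(I,\bar N_g)$ have tame homology groups, and hence tame homotopy groups. So the second factor is tame too.
\end{proof}

\begin{corollary}\label{cor:nilp}
The representations $H^i(T_g)$ are tame. If $\cB$ is a real Sullivan algebra of finite type and $\cB\to\Omega^*(T_g)$ is an isomorphism on cohomology in degrees $\leq b$, then $\pi_i(T_g)\otimes\bR\to\pi_i\langle\cB\rangle$ is an isomorphism for $2\leq i<b$.
\end{corollary}
\begin{proof}
The group $\Gamma_0$ acts unipotently on any tame representation. So the Serre and Hochschild--Serre spectral sequences, with Proposition \ref{prop:tame}, show that $T_g$ has tame cohomology. The same holds for every finite cover $T'$ of $T_g$ which is normal over $X_g$. The deck group of $T'\to T_g$ is finite and acts unipotently on $H^*(T')$, so it acts trivially, and $H^*(T')=H^*(T_g)$.

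Choose series as in the definition of tameness for $\Gamma_0$ and for the $\pi_i(T_g)$ with $i\leq b+1$. Take $\pi_1(T')$ to consist of the elements which act trivially on the finite quotients of these series and on the torsion of their abelian quotients. Then the $(b+1)$st Postnikov stage of $T'$ is nilpotent and of finite type, and the claim follows from Sullivan's theory \cite{Su,BG}.
\end{proof}

\subsection{The stable calculation}
Borel's theorem \cite{Bo}, as formulated in \cite[Section 2]{KRW1}, says that for a summand $U$ of a fixed tensor power of $H$ we have
\begin{equation}\label{eq:Borel}
H^*(G;U)\cong\bQ[\sigma_i\mid 4i>d]\otimes U^G,\qquad|\sigma_i|=4i-d,
\end{equation}
in a range of degrees tending to infinity with $g$. The $\sigma_i$ can be taken to be the classes occurring in the family signature theorem \cite{RW3}. These are compatible with stabilisation, and for a bundle of closed oriented manifolds they give the fibre integrals of the Hirzebruch classes $\cL_i\in P$. By \eqref{eq:Borel} in degree $1$, tame representations of $G$ are semisimple for large $g$.

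Fix $b$, and let $BG\to\cJ:=\prod_{0<4i-d\leq b+1}K(\bQ,4i-d)$ classify the $\sigma_i$. For large $g$ the composite $X_g\to\cJ$ is nullhomotopic, by Proposition \ref{prop:twisted}. A choice of nullhomotopy gives a map $T_g\to\Omega\cJ$, and so classes $\bar\sigma_i\in H^{4i-d-1}(T_g)$.

\begin{theorem}\label{thm:stable}
For all large enough $g$, and any choice of nullhomotopy, the map
$$\Sym(\bar\sigma_i)\otimes\bigoplus_{r\geq0}\bigl(H^{[r]}\otimes\cP(r)\bigr)_{\Sigma_r}\lra H^*(T_g)$$
is an isomorphism in degrees $\leq b$.
\end{theorem}
\begin{proof}
Let $\hat X$ and $\hat B$ be the homotopy fibres of $X_g\to\cJ$ and $BG\to\cJ$. Then $\hat X\simeq X_g\times\Omega\cJ$, and there is a fibre sequence $T_g\to\hat X\to\hat B$. By \eqref{eq:Borel}, for tame $U$ and large $g$ we have $H^*(\hat B;U)=U^G$ in degrees $\leq b+1$. Using Corollary \ref{cor:nilp}, the Serre spectral sequence therefore gives
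$$\Sym(\bar\sigma_i)\otimes H^*(X_g;(H^{[r]})^\vee)\overset{\cong}\lra\mathrm{Hom}_G(H^{[r]},H^*(T_g))$$
in degrees $\leq b$. For tame $U$ and large $g$, semisimplicity and Weyl's construction of the irreducible representations show that the evaluation map $\bigoplus_rH^{[r]}\otimes_{\Sigma_r}\mathrm{Hom}_G(H^{[r]},U)\to U$ is an isomorphism, with $r$ ranging over a set independent of $g$. The result now follows from Proposition \ref{prop:twisted}.
\end{proof}

\section{Characteristic classes}\label{sec:classes}

\subsection{A cube of moduli spaces}\label{sec:cube}
Fix positive integers $m$, $g$ and $\nu$, and put $L:=2\nu+3$. Write points of $\bR^d$ as $(h,z)\in\bR\times\bR^{d-1}$. For $S\subset\um$ consider the disc with corners
$$K_S:=\{0\leq h\leq(m+1)L,\ |z|\leq1\}\cup\bigcup_{j\in S}\{|h-jL|\leq1,\ |z|\leq L+1\},$$
and let $\rho_S\colon\bR^d\to\bR$ be the distance to it. Let $p_0:=(1,0)$, and choose points $p_j=(jL,z_j)$ with $|z_j|=L$. Then $\rho_S(p_j)=2\nu+2$ for $j\in\um\setminus S$.

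Form $N$ from $\bR^d$ by connected sum with $M$ at $p_0$, and with $W_g$ at each of $p_1,\ldots,p_m$. Choose a smooth proper map $q_0\colon N\to\bR^d$ which collapses submanifolds $N^0\cong M^\circ$ and $N^j\cong W_{g,1}$ to the points $p_0$ and $p_j$, and is an orientation-preserving diffeomorphism elsewhere. Put
$$U_S:=q_0^{-1}(\mathrm{int}\,K_S),\qquad U_S^+:=q_0^{-1}\{\rho_S<2\},\qquad H_j:=H^n_c(\mathrm{int}\,N^j),$$
and $H:=H_1\oplus\cdots\oplus H_m$. Both $U_S$ and $U_S^+$ have reduced cohomology $V\oplus H_S$.

Choose a bundle map $\ell_0\colon TN\to TM$ covering a collapse map which is constant outside a compact subset of $\mathrm{int}\,N^0$. As $N$ deformation retracts to the $N^j$ joined by arcs, we may prescribe it up to homotopy on each $N^j$ as in Section \ref{sec:Torelli}.

Let $\Diff(S)$ be the simplicial group of smooth families of diffeomorphisms of $N$ with compact support in $U_S$. Let $\Bun(S)$ be the simplicial set of smooth families of bundle maps $TN\to TM$ which equal $\ell_0$ outside a compact subset of $U_S$. The simplicial Borel constructions
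$$X(S):=\Bun(S)\hq\Diff(S)$$
are simplicial subsets of $X(\um)$, with $X(S)\cap X(S')=X(S\cap S')$. Let $T(S)\subset X(S)$ be the basepoint component of the Borel construction for the subgroup acting trivially on $H^*(N)$. Then $T(S)\simeq T_{g|S|}$, and $T(\emptyset)$ is equivalent to the basepoint component of $\cS^t(M)$.

\subsection{Propagators}
The following form is what will make our integrals compatible with the cube. Write $\mathrm{vol}$ for the ordinary form on $S^{d-1}$ underlying $\psi$.

\begin{lemma}\label{lem:beta}
There is a smooth map $\phi\colon C_2(\bR^d)\to S^{d-1}$, with $\phi(y,x)=-\phi(x,y)$, which is the direction of $x-y$ near the diagonal and has the following property. For each $S$, on the set where $\rho_S(x)>\rho_S(y)+1$, it is a smooth function of $x$ and the first coordinate of $y$.
\end{lemma}
\begin{proof}
Choose smooth functions $\chi_0,\chi_1\colon\bR\to[0,1]$ as follows: $\chi_0$ is even, is $1$ near $0$, and is supported in $(-\frac12,\frac12)$; $\chi_1$ is $1$ on $[-\frac18,\infty)$ and $0$ on $(-\infty,-\frac14]$. For $x=(h,z)$ and $y=(h',z')$, let $\phi(x,y)$ be the direction of
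$$\Bigl(h-h',\ \chi_0(h-h')\bigl(\chi_1(|z|^2-|z'|^2)\,z-\chi_1(|z'|^2-|z|^2)\,z'\bigr)\Bigr).$$
If this vector vanishes and, say, $|z|\geq|z'|$, then $h=h'$ and $z=\alpha z'$ with $\alpha\in[0,1]$, so $x=y$.

The function $\rho_S$ is $1$-Lipschitz, and for fixed $h$ it is a non-decreasing function of $|z|$. So if $\rho_S(x)>\rho_S(y)+1$ and $|h-h'|<\frac12$, then $|z|>|z'|+\frac12$. On the set in question the vector is therefore $(h-h',\chi_0(h-h')z)$.
\end{proof}

Let $\beta$ be a smooth symmetric form on $\bR^d\times\bR^d$ which equals $\phi^*\mathrm{vol}$ where $|x-y|\geq\frac12$.

Let $E=\triangle^p\times N$, and write $C_I(E):=\triangle^p\times C_I(N)$. A \emph{structure of type $S$} on $E$ is a pair $(\nabla,f)$ as follows. The first entry is a metric and compatible connection on the vertical tangent bundle, which is pulled back along $\ell_0$ outside a compact subset of $U_S$. The second is a cdga map $f\colon R\to\Omega^*(E)$ extending the Chern--Weil map of $\nabla$. We require that $f$ sends $\bar R$ to forms compactly supported in $\triangle^p\times U_S$, and that it induces $\ell_0^*\colon H^{>0}(M)\to H^*_c(N)$ on each fibre.

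A simplex of $T(\um)\cap X(S)$, with its bundle map $\ell$, has a structure of type $S$ given by pulling back the Levi-Civita connection and $f_M$. We write $(\nabla_0,f_0)$ for the structure at the basepoint. The connection turns $\psi$ into a form $\psi^\nabla$ on the sphere bundle $\partial C_2(E)$, where $\partial$ denotes the fibrewise boundary.

Given a structure, we seek the following forms.
\begin{enumerate}[(P1)]
\item Closed compactly supported $n$-forms $\epsilon(a)$ on $E$, linear in $a\in H$, which represent $a$ on each fibre and satisfy $\int_Nf(c)\epsilon(a)=0$ for $c\in V$.
\item A symmetric $(d-1)$-form $\eta$ on $C_2(E)$ and a form $\tau$ on $E$, such that
$$\dd\eta=\Delta+\omega,\qquad\eta|_{\partial}=\psi^\nabla+\tau,\qquad\int_{y\in N}\eta(x,y)f(c)(y)=0\ \text{ for }c\in V.$$
\end{enumerate}
Here and below, elements of $R$, $H$ and $\Lambda$ are interpreted as forms using $f$, $\epsilon$ and $\int c\mapsto\int_Nf(c)$. We write $\circ$ for composition of kernels, that is, $(\alpha\circ\alpha')(x,y)=\int_{w \in N}\alpha(x,w)\alpha'(w,y)$. Then $\Delta$ is the kernel of the orthogonal projection onto the $\Omega^*(\triangle^p)$-span of $f(V)$.

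We will twice construct $\eta$ by the following procedure. Start with any form $\eta_1$ satisfying the second condition in (P2), and set $\Theta:=\dd\eta_1-\Delta-\omega$. This is a cocycle in the complex of those forms on $C_2(E)$ whose restriction to the sphere bundle is pulled back from $E$. That complex is a fine resolution of the constant sheaf on $\triangle^p\times N\times N$. For $a,a'\in V\oplus H$, Stokes' theorem and (P1) give
\begin{equation}\label{eq:obs}
\int_{N\times N}\Theta\,a(x)a'(y)=\dd\int_{N\times N}\eta_1\,a(x)a'(y),
\end{equation}
as the boundary term $\int_Naa'$ cancels the contribution of $\Delta+\omega$. If $\Theta$ has a primitive in this complex, then subtract it from $\eta_1$ and symmetrise. The result $\eta_2$ satisfies the first two conditions in (P2). By Stokes' theorem $\eta_2\circ\Delta$ is a closed smooth form on $\triangle^p\times N\times N$, so
\begin{equation}\label{eq:project}
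\eta:=\eta_2-\Delta\circ\eta_2-\eta_2\circ\Delta+\Delta\circ\eta_2\circ\Delta
\end{equation}
satisfies all three.

\begin{lemma}\label{lem:background}
Over a point, the structure $(\nabla_0,f_0)$ admits forms $\epsilon_0$ and $\eta_0$ satisfying (P1) and (P2), such that $\epsilon_0(H_j)$ is supported in $\mathrm{int}\,N^j$, and $\eta_0':=\eta_0-(q_0\times q_0)^*\beta$ vanishes on $O:=\{|q_0(x)-q_0(y)|\geq1\}$.
\end{lemma}
\begin{proof}
Any closed representatives $\epsilon_0$ with these supports will do. Let $\eta_1$ be the sum of $(q_0\times q_0)^*\beta$ and an extension of $\psi^{\nabla_0}$ supported very near the diagonal. Then $\Theta$ vanishes near $O$. The Leray spectral sequence for $q_0\times q_0$ gives
$$H^d(N\times N,O)\cong\bR\oplus\bigoplus_{j=0}^mH^d(N^j\times N^j).$$
The first summand is detected by integrating over $\{x\}\times N$, for $x$ far from the $N^j$. The integral of $\Theta$ is zero there by Stokes' theorem, as $\psi^{\nabla_0}$ and $\phi^*\mathrm{vol}$ have the same integral over a sphere around $x$. The other components of $[\Theta]$ vanish by \eqref{eq:obs}. So we obtain $\eta_2$ agreeing with $\eta_1$ on $O$. The corrections in \eqref{eq:project} vanish on $O$, because $q_0$ is constant on the support of $f_0(V)$.
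\end{proof}

\begin{definition}
Given a structure of type $S$, a \emph{propagator of type $S$} consists of forms $\epsilon$ and $\eta$ satisfying (P1) and (P2), and a smooth map $q\colon E\to\bR^d$, such that:
\begin{enumerate}[(i)]
\item $q$ equals $q_0$ outside a compact subset of $U_S$, and sends $\triangle^p\times U_S$ into $\mathrm{int}\,K_S$;
\item $\epsilon(H_S)$ is supported in $\triangle^p\times U_S$, and $\epsilon=\epsilon_0$ on $H_j$ for $j\notin S$;
\item $\eta-(q\times q)^*\beta$ equals $\eta_0'$ outside a compact subset of $U_S^+\times U_S^+$.
\end{enumerate}
\end{definition}

By Lemma \ref{lem:background}, these conditions are preserved by those families of diffeomorphisms in $\Diff(S)$ which act trivially on cohomology. Type $S$ implies type $S'$ whenever $S\subset S'$.

\begin{lemma}\label{lem:extend}
Given a structure of type $S$ over $\triangle^p$, with $p\geq0$, any propagator of type $S$ over $\partial\triangle^p$ extends to one over $\triangle^p$.
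\end{lemma}
\begin{proof}
The map $q$ extends because $\mathrm{int}\,K_S$ is contractible.

For $a\in H_S$ and $p=0$, choose any representative $\epsilon(a)$. For $p\geq1$ the obstruction to extending $\epsilon(a)$ as a closed form lies in $H_c^{n+1-p}(U_S)$. If $p=1$ it vanishes, as both ends represent $a$. If $p\geq2$ it is detected by the numbers $\int_{\partial\triangle^p}\int_Nf(c)\epsilon(a)$ with $c\in V$, which vanish by (P1). Subtracting from the extension its orthogonal projection onto $f(V)$ achieves (P1), and changes nothing over $\partial\triangle^p$.

Using a partition of unity, choose $\eta_1$ which extends the given form and satisfies (iii) and the second condition in (P2). We claim that $\Theta$ has compact support in $\triangle^p\times U_S^+\times U_S^+$. Away from a compact subset, either neither point lies in $U_S$ and all forms agree with those of Lemma \ref{lem:background}, or one lies in $U_S$ and the other has $\rho_S>1$. In the second case $\dd\eta_1$, $\Delta$ and $\omega$ all vanish. This proves the claim.

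So $[\Theta]\in H_c^{d-p}(U_S^+\times U_S^+)$. The dual group $H^{d+p}(U_S^+\times U_S^+)$ is spanned by products of classes $a,a'\in V\oplus H_S$. By \eqref{eq:obs}, the pairing of $[\Theta]$ with such a product is $\pm\int_{\partial\triangle^p}\int_{N\times N}\eta\,a(x)a'(y)$. This vanishes by (P2) if $a$ or $a'$ lies in $V$. If both lie in $H$ then the inner integral has degree $-1$, so it vanishes too. We therefore obtain $\eta_2$, extending the given form and satisfying (iii).

It remains to see that \eqref{eq:project} preserves (iii). Let $c\in V$, and let $x$ lie outside a large compact subset of $U_S^+$. For $y$ in the support of $f(c)$ we have $\eta_2=(q\times q)^*\phi^*\mathrm{vol}$, which by Lemma \ref{lem:beta} has degree at most $1$ in the direction of $y$. As $|c|\leq d-2$, it follows that $\int_y\eta_2(x,y)f(c)(y)=0$.
\end{proof}

\subsection{Configuration space integrals}
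Given a propagator, a graph $x$ with vertex set $I$ determines a form on $C_I(E)$: we use $\eta$ for edges, $\tau$ for loops, $f$ for labels and $\epsilon$ for legs. The next lemma is a dimension count of the kind used in \cite{Ko,KT}.

\begin{lemma}\label{lem:vanish}
Suppose that the propagator has type $S$, and that in the graph $x$ every vertex of valence $\leq2$ is labelled in $\bar R$. Then the form of $x$ vanishes wherever some vertex has $\rho_S\circ q>2|I|+1$.
\end{lemma}
\begin{proof}
It suffices to work near a configuration of distinct points. One of the $|I|$ intervals $[2i,2i+1]$, for $1\leq i\leq|I|$, contains the value of $\rho_S\circ q$ at no vertex. Call the vertices above this interval \emph{outer}, and say there are $u\geq1$ of them. If an outer vertex is labelled in $\bar R$ then the form vanishes, so we may suppose that they all have valence $\geq3$.

Let $w$ be the number of edges with exactly one outer end. By Lemma \ref{lem:beta} and conditions (i)--(iii), the product of the forms of all edges and legs which meet an outer vertex is locally pulled back from $N^u\times\bR^w$. Its degree minus $w$ receives $(d-1)/2$ from each half of an edge with both ends outer, $n$ from each leg, and $d-2$ from each of the $w$ remaining edges. The total is at least $\frac32(d-1)u>du$, so the product vanishes.
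\end{proof}

In particular these forms have compact support, and we may define $Z(x)\in\Omega^*(\triangle^p)$ by integrating over $C_I(N)$.

\begin{theorem}\label{thm:Z}
There is a cdga map $Z\colon\cG(R;H)\to\Omega^*(T(\um))$ with the following properties.
\begin{enumerate}[(i)]
\item If $x$ has at most $\nu$ vertices and has a leg in $H_j$ with $j\notin S$, then $Z(x)$ vanishes on $T(S)$.
\item If $x$ is a single vertex with closed label $c$ and legs $a_1,\ldots,a_r\in H_S$, then on $T(S)$ the form $Z(x)$ represents $p_!(\ell^*c\cdot\epsilon(a_1)\cdots\epsilon(a_r))$.
\end{enumerate}
\end{theorem}
\begin{proof}
Each simplex of $T(\um)$ lies in $X(S)$ for a smallest $S$. By Lemma \ref{lem:extend} and induction over the nondegenerate simplices, choose compatible propagators having these types. At the basepoint we use $(q_0,\epsilon_0,\eta_0)$.

On the face of $C_I(E)$ indexed by $J$, the form $\eta_{ij}$ with $i,j\in J$ restricts to $\psi^\nabla_{ij}+\tau$. So the integral of the form of $x$ over the fibrewise boundary is $Z(\delta''x)$. Restricting $\dd\eta=\Delta+\omega$ to the sphere bundle shows that $\dd\tau$ is the form of $\delta'\eta_{ii}$. Stokes' theorem now gives $\dd Z(x)=Z(\delta'x)-Z(\delta''x)$. By Fubini's theorem $Z$ is multiplicative, and by (P1) and (P2) it respects the relations of Definition \ref{def:G}.

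In (i), the vertex carrying the leg must lie in $N^j$, where $\rho_S\circ q=2\nu+2$, so Lemma \ref{lem:vanish} applies. Part (ii) holds because (P1) gives the normalisation \eqref{eq:normal}.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

\begin{lemma}\label{lem:descent}
If $m\geq2$ and $2\leq k<m(n-2)+3-d$, then
$$\pi_k(T(\emptyset))\lra\pi_k\bigl(\operatorname*{holim}_{S\neq\emptyset}T(S)\bigr)$$
is an isomorphism.
\end{lemma}
\begin{proof}
The maps $\Omega^2T(S)\to\Omega^2X(S)$ are equivalences, so we may replace $T$ by $X$. Let $\bar U$ be the closure of $U_{\um}$, and let $Q_j$ be the closure of $U_{\{j\}}\setminus U_\emptyset$. The $Q_j$ are disjoint, and each is obtained from a collar on $Q_j\cap\partial\bar U$ by attaching $n$-handles.

Goodwillie and Klein \cite[Theorem B]{GK} show that for $m\geq2$ such triads, of handle dimensions $n_j$ in a manifold of dimension $d>3$, the cube of spaces of embeddings of their disjoint unions is $(3-d+\sum_j(d-n_j-2))$-cartesian. So $S\mapsto\Emb(\bigsqcup_{j\notin S}Q_j,\bar U)$ is $(m(n-2)+3-d)$-cartesian.

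By isotopy extension, $\Diff(S)$ is naturally equivalent to the homotopy fibre of the restriction map from $\Diff_\partial(\bar U)$ to this embedding space. Similarly $\Bun(S)$ is the homotopy fibre of restriction from $\Bun(\um)$ to a product indexed by $j\notin S$, so the cube $\Bun(-)$ is cartesian. Finally, $\Omega X(S)$ is the homotopy fibre of $\Diff(S)\to\Bun(S)$. The total homotopy fibres of $X(-)$ and of the cube of embedding spaces therefore have equivalent loop spaces, which gives the result.
\end{proof}

We will use the following standard fact about a Sullivan algebra $\cB$ of finite type, with complex of indecomposables $Q\cB$. The chain maps $\varphi\colon Q\cB\to\Omega^*(\triangle^\bullet)$ of degree $-1$ form a simplicial vector space, and $\varphi\mapsto\dd t\wedge\varphi$ defines a natural weak equivalence from it to $\Omega\langle\cB\rangle$. This follows by induction over the generators, as in \cite{BG}. In particular $\pi_k\langle\cB\rangle\cong H^k(Q\cB)^\vee$ for $k\geq2$, and after looping, homotopy limits of such spaces may be calculated in real chain complexes.

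\begin{proof}[Proof of Theorem \ref{thm:A}]
Fix $k\geq2$. We make the following choices, in this order.

Choose $m\geq2$ with $m(n-2)+3-d>k$, and put $b:=k+m+1$. Choose $g$ such that Proposition \ref{prop:alg} and Theorem \ref{thm:stable} hold in degrees $\leq b$ for all genera $\geq g$. Let $\cG'(S)\subset\cG(A;H_S)$ be the sub-cdga generated by the connected graphs with at most $2b+2$ half-edges. It is finitely generated, and by Lemma \ref{lem:degree} it contains everything of degree $\leq b+1$. Choose a section $\mathsf s$ as in Lemma \ref{lem:pr}. Finally, choose $\nu$ strictly larger than the number of vertices of any graph occurring in the image under $\mathsf s$ of a generator of $\cG'(\um)$.

Apply Section \ref{sec:classes} with these $m$, $g$ and $\nu$. Choose a nullhomotopy of the map to $\cJ$ on the basepoint component of $X(\um)$, and closed forms on $T(\um)$ representing the resulting classes $\bar\sigma_i$. Their restrictions to each $T(S)$ with $S\neq\emptyset$ are classes to which Theorem \ref{thm:stable} applies. Put
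$$\cB(S):=\cG'(S)\otimes\Sym(\bar\sigma_i).$$
This is the quotient of $\cB(\um)$ by the graphs with a leg in some $H_j$ with $j\notin S$. As $\mathsf s$ preserves $\mathcal I_{\{j\}}$, Theorem \ref{thm:Z} (i) shows that $Z\circ\mathsf s$ and the $\bar\sigma_i$ induce compatible maps $\cB(S)\to\Omega^*(T(S))$. These form a strictly commuting map of cubes
$$T(S)\lra\langle\cB(S)\rangle.$$

Suppose that $S\neq\emptyset$. If $x\in\cG(A;H)$ is a single vertex with a closed label, then $\mathsf s(x)$ is cohomologous to a single vertex labelled by a closed lift of this label, because $\mathrm{pr}$ is a quasi-isomorphism. So by Proposition \ref{prop:alg}, Theorem \ref{thm:Z} (ii) and Theorem \ref{thm:stable}, the map $\cB(S)\to\Omega^*(T(S))$ is an isomorphism on cohomology in degrees $\leq b$. By Corollary \ref{cor:nilp}, $\pi_i(T(S))\otimes\bR\to\pi_i\langle\cB(S)\rangle$ is an isomorphism for $2\leq i\leq k+m$. The homotopy limit of a punctured $m$-cube is an iterated homotopy pullback of depth $m-1$. By the five lemma, then,
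\begin{equation}\label{eq:holim}
\pi_k\bigl(\operatorname*{holim}_{S\neq\emptyset}T(S)\bigr)\otimes\bR\overset{\cong}\lra\pi_k\bigl(\operatorname*{holim}_{S\neq\emptyset}\langle\cB(S)\rangle\bigr).
\end{equation}

By Lemma \ref{lem:descent} the left-hand side is $\pi_k(\cS^t(M))\otimes\bR$. For the right-hand side, split $Q\cB(S)$ as a graded vector space according to which $H_j$ occur among the legs. This shows that the total cofibre of the cube $S\mapsto Q\cB(S)^\vee$ is dual to the span of those connected graphs in which every $H_j$ occurs. By Lemma \ref{lem:degree} these lie in degrees $\geq m(n-1)+3-d$, so the total fibre has homology only in degrees $\geq m(n-2)+3-d>k$. The right-hand side of \eqref{eq:holim} is therefore
\[\pi_k\langle\cB(\emptyset)\rangle=H^k(\GC(A))^\vee\oplus\bL_k.\qedhere\]
\end{proof}

\section{The connecting map}\label{sec:B}

\subsection{The formula}
Let $\mathfrak a$ be the chain complex of $P$-linear derivations $R\to\bar R$, graded by the amount by which they lower degree. Let $D\in\mathfrak a$ be a cycle of degree $k\geq2$. Adjoin a variable $t$ of degree $k$ with $t^2=0$, and consider the algebra map $\Phi:=\mathrm{id}+tD$. It acts on $\Lambda$ by $\int a\mapsto\int\Phi(a)$, and we write $\Delta^\Phi$ for the image of $\Delta$.

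Composition of kernels makes sense for graphs: $(\alpha\circ\alpha')_{ij}$ means adjoining a new vertex $l$ and multiplying by $\alpha_{il}\alpha'_{lj}$. Define $\hat\Phi\colon\cG(R)\to\cG(R)[t]/(t^2)$ by applying $\Phi$ to labels and scalars, and substituting
\begin{equation}\label{eq:sub}
\eta\longmapsto\eta-\Delta^\Phi\circ\eta-\eta\circ\Delta^\Phi
\end{equation}
at every edge and loop.

The relations of Definition \ref{def:G} say that $\Delta$ and $\Delta^\Phi$ are idempotent and that $\eta\circ\Delta=0$. So the corrections in \eqref{eq:sub} are divisible by $t$, and $\Delta^\Phi\circ\eta\circ\Delta^\Phi=0$. The first fact shows that $\hat\Phi$ adds at most one vertex to a graph, and the second shows that it respects the relations. It commutes with $\delta$ for two reasons. Firstly, the corrections do not involve the edge being replaced and $\Phi$ fixes $P$, so $\hat\Phi$ is compatible with collapsing sets of original vertices. Secondly, a new vertex only takes part in the contraction of its own edge, by Lemma \ref{lem:local}. Including these contractions, the differential of the right-hand side of \eqref{eq:sub} is
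$$\Delta-(\Delta^\Phi\circ\Delta-\Delta^\Phi)-(\Delta\circ\Delta^\Phi-\Delta^\Phi)=\Delta^\Phi+(\Delta-\Delta^\Phi)\circ(\Delta-\Delta^\Phi)=\Delta^\Phi,$$
with the additional term $-e$ in the case of a loop.

Let $\zeta\colon\cG(R)\to\cG(A)\to\bR$ be $\mathrm{pr}$ followed by the unique augmentation. The coefficient of $t$ in $\zeta\circ\hat\Phi$ is a closed $\zeta$-derivation, so is a cycle in the dual of the indecomposables of $\cG(R)$. Filtering by the number of edges shows that $\cG(R)$ and $\cG(A)$ are cofibrant $\mathbb Z$-graded cdgas, so $\mathrm{pr}$ is a quasi-isomorphism on indecomposables. We therefore obtain a class
$$\partial'[D]\in H^k(\GC(A))^\vee.$$
It is represented by the coefficient of $t$ in $\zeta\circ\hat\Phi\circ\mathsf s$, for any section $\mathsf s$.

If $k+d+1=4i$, then choose $y_i\in R$ with $\dd y_i=\cL_i$, and set $\partial''[D]:=\int\pi(Dy_i)\in\bL_k$. Otherwise set $\partial''=0$. We define $\partial_k:=(\partial',\partial'')$.

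\subsection{Proof of Theorem \ref{thm:B}}
We keep the choices of Section \ref{sec:A}, and write $U:=U_\emptyset$. An element of $\pi_k(\hAut(TM,D^d))=\pi_k(\Bun(\emptyset))$ is represented by a family $\ell$ of bundle maps over $\triangle^k$ which equals $\ell_0$ over $\partial\triangle^k$. It gives a structure of type $\emptyset$, which we deform relative to $\partial\triangle^k$ in two steps.

First choose a path from its metric and connection to $\nabla_0$. As $P\to R$ is a cofibration, $f$ extends along this path. Now let $t$ be a top form on $\triangle^k$ with support in the interior and integral $1$. The inclusion of $t\cdot\Omega^*_c(U)$ into the compactly supported forms on $(\triangle^k,\partial\triangle^k)\times U$ is a quasi-isomorphism, as is $f_0\colon\bar R\to\Omega_c^*(U)$. So there is a further homotopy, through maps of $P$-algebras, from $f$ to $f_0\circ(\mathrm{id}+tD)$ for a cycle $D\in\mathfrak a$. The assignment $[\ell]\mapsto[D]$ is the usual isomorphism
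$$\pi_k(\hAut(TM,D^d))\otimes\bR\cong H_k(\mathfrak a)$$
for based self-maps of $M$ over $B\SO(d)$; see \cite[Section 11]{Su} and \cite{FLS}.

The resulting structure has a propagator of type $\emptyset$ given by $q_0$, $\epsilon_0$, and the result of applying \eqref{eq:sub} to $\eta_0$. By Lemma \ref{lem:extend}, this and the original propagator extend over the deformation. Let $\cG_\nu(R)\subset\cG(R)$ be generated over $\Lambda$ by the connected graphs with at most $\nu$ vertices. By Lemma \ref{lem:vanish}, the integrals of a propagator of type $\emptyset$ define a cdga map on $\cG_\nu(R)$; write $Z_0\colon\cG_\nu(R)\to\bR$ for that of $\eta_0$. By Fubini's theorem and our choice of $\nu$, the image of $[\ell]$ in $\pi_k\langle\cG'(\emptyset)\rangle$ is represented by
$$\cG'(\emptyset)\xrightarrow{\ \hat\Phi\circ\mathsf s\ }\cG_\nu(R)[t]/(t^2)\xrightarrow{\ Z_0\ }\bR[t]/(t^2)\subset\Omega^*(\triangle^k).$$
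The proof of Lemma \ref{lem:pr} shows that the cofibrant cdga $\cG_\nu(R)$ is quasi-isomorphic to a Sullivan algebra generated in positive degrees. Hence any two of its augmentations are homotopic. Replacing $Z_0$ by $\zeta$ therefore changes this class by the action of an element of $\pi_1\langle\cG'(\emptyset)\rangle$ which does not depend on $\ell$. After composing the isomorphism of Theorem \ref{thm:A} with this automorphism, the first component of the image of $[\ell]$ is $\partial'[D]$.

For the second component, suppose that $k+d+1=4i$. Let $X$ be the basepoint component of $X(\um)$, and let $B:=B\Diff(\um)$. As $X$ is acyclic in this range, the class $\sigma_i=p_!(\cL_i)\in H^{k+1}(B)$ has a unique lift to $H^{k+1}(B,X)$. Up to a fixed sign, $\bar\sigma_i[\ell]$ is the value of this lift on $[\ell]\in\pi_{k+1}(B,X)$. The Chern--Weil form of $\cL_i$ vanishes identically for a connection pulled back from $M$, as its degree exceeds $d$. So this value is the integral of the Chern--Weil form over $\triangle^k\times[0,1]\times N$, for our path of connections. That form is $\dd f(y_i)$, and $f(y_i)$ vanishes at the start of the deformation, again by degree. By Stokes' theorem the integral is $\pm\int_Nf_0(Dy_i)=\pm\partial''[D]$, and the sign may be absorbed into the isomorphism.

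This proves the first statement, and the second follows from the long exact sequence of
$$\Diff(M,D^d)\lra\hAut(TM,D^d)\lra\cS^t(M).$$
Finally, $\partial_k$ depends only on $P\to R\to A$, the fundamental class, and algebraic choices. As $P$ is free with zero differential, a cdga map out of it is determined up to homotopy by its effect on cohomology. The Euler class is determined by the oriented homotopy type. So the same data can be used for any two manifolds related by an oriented real homotopy equivalence which preserves the Pontrjagin classes.\qed

\end{document}
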